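\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\bbH}{\mathbb H}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\fcg}{\mathcal C^{\dagger}}
\newcommand{\qcg}{\mathcal{QC}^{\dagger}}
\newcommand{\dd}{d^{\dagger}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}
\newcounter{foo}
\newtheorem{theo}[foo]{Theorem}
\newtheorem{cor}[foo]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Graphs of Quasicircles and Quasi-Isometries of $\Homeo_0(S)$}
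\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the quasi-isometries of the identity component of the homeomorphism group of a closed, oriented surface $S$ of genus at least $2$. Each of them is a bounded distance from conjugation by a unique homeomorphism of $S$. The proof recovers the graph of essential quasicircles on $S$ from the divergence of the group.
\end{abstract}
\maketitle

\stepcounter{section}

Mann--Rosendal proved \cite{MR} that the identity component $\Homeo_0(M)$ of the homeomorphism group of a compact manifold has a canonical quasi-isometry type, although this group is neither finitely generated nor locally compact. When $M$ is a closed, oriented surface $S$ of genus $g\geq 2$, work of Militon \cite{Mil} makes the metric explicit. Fix a hyperbolic metric on $S$. Each $f\in\Homeo_0(S)$ has a unique lift $\tilde f$ to $\bbH^2$ that commutes with the deck group, and one may use
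\[
D(f,f')=\|f^{-1}f'\|,\qquad \|f\|=\sup_{y\in\bbH^2}d_{\bbH^2}(y,\tilde fy).
\]
The resulting space is very large: every separable metric space embeds in it quasi-isometrically \cite{MR}.

Geometric group theory also reaches these groups through the \textit{fine curve graph} $\fcg(S)$ of Bowden--Hensel--Webb \cite{BHW}, which records disjointness of actual essential curves in $S$. Automorphisms of this graph and of several variants are induced by homeomorphisms \cite{Boo,LRW,LMPVY}. Booth--Nolte--Verberne \cite{BNV} proved this for the subgraph $\qcg(S)$ of quasicircles. They also showed that $\qcg(S)$ is hyperbolic, with the aim of using it to study the quasiconformal group geometrically.

\vspace{0.3cm}

A basic question about the geometry of any group is which maps preserve it. We use these graphs to answer that question for $\Homeo_0(S)$.

\begin{theo}\label{thm-main}
Let $S$ be a closed, oriented surface of genus $g\geq 2$. For each $K$ there is a $C$ with the following property. If $\Phi$ is a $K$-quasi-isometry of $\Homeo_0(S)$, then there are $h,k\in\Homeo(S)$ with $hk\in\Homeo_0(S)$ and
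\[
D(\Phi(f),hfk)\leq C\qquad\text{for all }f\in\Homeo_0(S).
\]
The homeomorphism $h$ is unique, and conjugation defines an isomorphism
\[
\Homeo(S)\longrightarrow \mathrm{QI}(\Homeo_0(S)).
\]
\end{theo}

Here $\mathrm{QI}$ is the group of quasi-isometries up to finite distance. Theorem \ref{thm-main} is a coarse counterpart of Whittaker's theorem \cite{Whi} that isomorphisms between homeomorphism groups are conjugations. It shows that the extended mapping class group is the quotient of $\mathrm{QI}(\Homeo_0(S))$ by the left translations. A $C^0$-dense subgroup is coarsely dense for $D$, so the theorem also computes the quasi-isometry groups, for this metric, of the identity components of the diffeomorphism and quasiconformal groups. It has the following consequence.

\begin{cor}\label{cor-groups}
Let $H$ be a group with a left-invariant metric that is quasi-isometric to $\Homeo_0(S)$. Then some finite-index subgroup of $H$ has a homomorphism to $\Homeo_0(S)$ that is a quasi-isometry.
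\end{cor}

The closest earlier results are the quasi-isometric rigidity of mapping class groups, due to Hamenst\"adt \cite{Ham} and Behrstock--Kleiner--Minsky--Mosher \cite{BKMM}, and of curve graphs, due to Rafi--Schleimer \cite{RS}. These rest on Dehn twist flats of top dimension. The group $\Homeo_0(S)$ contains no Dehn twists, and it has flats of infinite dimension. Moreover, its orbits in $\qcg(S)$ are single isotopy classes, which are neither coarsely dense nor quasiconvex (see also \cite{DS}). Our first task is to show that the group still sees the whole graph.

\begin{theo}\label{thm-extend}
Fix an essential curve $c_0$. For each $K$-quasi-isometry $\Phi$ of $\Homeo_0(S)$ there is a $K'$-quasi-isometry $\Phi^\dagger$ of $\fcg(S)$, equivalently of $\qcg(S)$, so that $\Phi^\dagger(fc_0)$ is within $K'$ of $\Phi(f)c_0$ for all $f$. The constant $K'$ depends only on $K$, $S$ and $c_0$.
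\end{theo}

This follows from a formula for divergence in $\Homeo_0(S)$ (Proposition \ref{prop-div}). We then show that $\Phi^\dagger$ is close to a homeomorphism. That step applies to any quasi-isometry of the graph, and so includes the fine version of the Rafi--Schleimer theorem proposed by Le~Roux--Wolff \cite{LRW}.

Our proof needs disjoint curves that are not isotopic, and so leaves open:

\begin{question}
Does Theorem \ref{thm-main} hold for the torus?
\end{question}

\subsection{Outline}
In \S\ref{s-markings} we treat homeomorphisms as markings, and in \S\ref{s-domains} we develop projections for them. We prove Theorem \ref{thm-extend} in \S\ref{s-extend}. In \S\ref{s-classes} we use the homology of the curve complex to show that quasi-isometries respect isotopy classes, which allows us to apply \cite{BKMM}. In \S\ref{s-homeo} we recover the points of $S$ and complete the proof.

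\section{Markings}\label{s-markings}

Write $G=\Homeo(S)$, $G_0=\Homeo_0(S)$ and $\Gamma=G/G_0$, and let $\pi$ be the deck group. A constant is \textit{uniform} if it depends only on $S$. A quantity is \textit{bounded} if it has a bound in terms of $S$ and the constants in the hypotheses at hand. The letter $C$ denotes constants that may change from line to line.

Curves are simple, closed and essential. We write $\dd$ for the metric on $\fcg=\fcg(S)$, which is hyperbolic \cite{BHW}, and $\mathcal C(S)$ for the curve complex. The interior vertices of a path in $\fcg$ can be perturbed to PL curves, which are quasicircles. So the PL curves and the quasicircles span isometrically embedded, $1$-dense subgraphs. In surgery arguments all arcs and curves are PL.

\subsection{Sizes}
We call elements of $G$ \textit{markings}. The \textit{$m$-size} $|a|_m$ of a path $a$ in $S$ is the diameter of a lift of $m^{-1}\circ a$. The size of a curve is the largest size of a path going once around it. For $m,p\in G_0$ we have
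\begin{equation}\label{eq-size}
\bigl||a|_m-|a|_p\bigr|\leq 2D(m,p).
\end{equation}
The \textit{crossing number} $\iota(a,b)$ of two paths is the number of lifts of $b$ that meet a given lift of $a$. It is bounded if both paths have bounded $m$-size. We write $i(a,b)$ for the geometric intersection number of two isotopy classes.

\begin{theorem}[Militon {\cite[\S3]{Mil}}, Mann--Rosendal {\cite[\S2]{MR}}]\label{thm-militon}
For each $\varepsilon>0$ there is a $C_\varepsilon$ so that every $f\in G_0$ is a product of at most $C_\varepsilon(\|f\|+1)$ elements $k\in G_0$ with $\|k\|\leq\varepsilon$.
\end{theorem}

A \textit{chain} is a sequence in $G_0$ whose consecutive terms satisfy $D\leq1$. So any $p,q\in G_0$ are joined by a chain of length at most $C(D(p,q)+1)$. Let $d$ be the left-invariant word metric on $G$ defined by $\{\|f\|\leq1\}$ and finitely many homeomorphisms whose classes generate $\Gamma$.

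\begin{lemma}\label{lem-bounded}
The distance $d(m,m')$ is bounded if and only if paths of $m$-size at most $1$ have bounded $m'$-size. For $m,m'\in G_0$ this holds if and only if $D(m,m')$ is bounded.
\end{lemma}

\begin{proof}
Generators lift to uniform quasi-isometries, which gives one direction. Conversely, suppose that sizes are bounded. Lift $f=m'^{-1}m$ so that a base point is sent into a fixed fundamental domain. The lift conjugates the standard generators of $\pi$ to elements of bounded length, so it induces one of finitely many automorphisms. Thus $f=f_0k$, where $f_0$ is from a finite list and $k\in G_0$ is bounded on a fundamental domain. Hence $\|k\|$ is bounded, and Theorem \ref{thm-militon} applies.
\end{proof}

Fix a simple closed geodesic $c_0$. By Theorem \ref{thm-militon} the orbit map $m\mapsto mc_0$ is coarsely Lipschitz. It is also coarsely onto. Let $c_m$ be a close PL approximation of $mc_0$, and write $\dd(m,\cdot)$ for $\dd(c_m,\cdot)$.

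\begin{lemma}\label{lem-push}
Each isotopy class has infinite diameter in $\fcg$. If $h\in G$ moves all curves of one isotopy class a bounded distance, then $h$ is the identity.
\end{lemma}

\begin{proof}
Let $x\neq y$, and let $k\in G_0$ push $x$ around a filling loop that avoids $y$. Let $c$ be a curve in the class that avoids $x$ and $y$. Then $k$ is pseudo-Anosov relative to $x$ \cite{Kra}, so $k^nc$ tends to infinity in $\mathcal C(S-x)$ \cite{MM1}. On the other hand $k^nc$ is constant in $\mathcal C(S-y)$. Distances in these graphs are lower bounds for $\dd$, which proves the first claim. If $h(x)=y$, then $hk^nc$ tends to infinity in $\mathcal C(S-y)$, so $\dd(k^nc,hk^nc)\to\infty$.
\end{proof}

\subsection{Filling graphs}
Let $X\subset S$ be a connected finite graph, with preimage $\tilde X\subset\bbH^2$. It \textit{carries} the stabilizer $H_X$ of a component of $\tilde X$, and it \textit{fills} if $H_X=\pi$. A nontrivial $H_X$ is the group of an essential subsurface. So along an increasing sequence of graphs, $H_X$ grows only a uniform number of times.

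Let $\mathbf a=(a_1,\dots,a_n)$ be embedded arcs. A \textit{fragment} of level $j$ is the closure of a component of $a_j-(a_1\cup\dots\cup a_{j-1})$. There may be very many fragments, but any two have crossing number at most $2$. We enter a curve in such a list as two arcs.

\begin{lemma}\label{lem-fragments}
If $X=\bigcup a_j$ is connected, then some number of fragments, bounded in terms of $n$, have connected union carrying $H_X$.
\end{lemma}

\begin{proof}
The \textit{parents} of a fragment are the fragments of lower level that meet it. Each contains one of its endpoints, so there are at most $4n$. Thus a fragment $e$ and its ancestors form a connected set $\bar e$ of boundedly many fragments. This set contains a \textit{root}, that is, a fragment without parents. There are at most $n$ roots.

Start with the union $E$ of the roots. If a lift of some $\bar e$ meets two components of $\tilde E$, add $\bar e$ to $E$. This merges two components of $E$ or enlarges the group carried by one, so it happens boundedly often. At the end, each lifted fragment, together with its lifted ancestors, meets exactly one component of $\tilde E$. Two lifted fragments that intersect have a lifted root in common, so they determine the same component. Hence the components of $\tilde E$ and of $\tilde X$ are in bijection.
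\end{proof}

\begin{lemma}\label{lem-fill}
Let $X$ be a filling union of $n$ embedded arcs of $m$-size at most $L$, where $L\geq1$. There is a $C_n$ so that:
\begin{enumerate}
\item A path with crossing number at most $k$ with each arc has $m$-size at most $C_n(k+1)L$.
\item If the arcs also have $p$-size at most $L$, then $d(m,p)$ is bounded in terms of $n$ and $L$. If moreover $m,p\in G_0$, then $D(m,p)\leq C_nL$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem-fragments} we may assume that the arcs are the edges of an embedded graph. Each face of $\tilde X$ then has $m$-diameter at most $2nL$, which gives (1). The first claim of (2) follows from (1) and Lemma \ref{lem-bounded}.

For the second claim, let $y$ be a vertex of $\tilde X$, and put $u=\tilde m^{-1}y$ and $v=\tilde p^{-1}y$. There are non-commuting $g_1,g_2\in\pi$ that move both $u$ and $v$ by at most $2nL$. So $u$ and $v$ are within $C_nL$ of both axes. If $d_{\bbH^2}(u,v)$ were a large multiple of $L$, the axes would be extremely close along a segment much longer than the translation lengths. Then $[g_1,g_2]$ would move a point by less than the systole, which is impossible. Finally, every point lies in a face of diameter at most $2nL$ in both markings.
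\end{proof}

If $\bigcup a_j$ fills, Lemma \ref{lem-fragments} gives a filling graph with boundedly many edges. We can take it to contain the fragments of the first few arcs. Let $\mu(\mathbf a)$ be a marking that takes one of finitely many standard graphs to this graph. By Lemma \ref{lem-fill}, \textit{all fragments have bounded size in $\mu(\mathbf a)$, and any marking in which they all have bounded size is boundedly close to $\mu(\mathbf a)$}.

\subsection{Gates}
Let $N$ be an embedded arc, a curve, or a pair of disjoint curves. For $q\in G$, choose a list $\mathbf x_q$ of uniformly many arcs of uniform $q$-size whose union fills and meets $N$. The \textit{gate} of $q$ is $g_N(q)=\mu(N,\mathbf x_q)$.

\begin{lemma}\label{lem-gate}
The following hold.
\begin{enumerate}
\item $N$ has uniform size in $g_N(q)$. A path of bounded $q$-size whose interior misses $N$ has bounded size in $g_N(q)$.
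\item The map $g_N$ is coarsely Lipschitz for $d$, with uniform constants. If $N$ has bounded $q$-size, then $d(q,g_N(q))$ is bounded.
\item A curve of bounded $q$-size is boundedly close to $c_q$. Two curves with bounded crossing number are boundedly close.
\item Let $N$ be a multicurve of bounded $q$-size that is isotopic to a fixed $N_0$, and let $q\in G_0$. Then some $q'\in G_0$ at bounded distance from $q$ has $q'(N_0)=N$.
\end{enumerate}
\end{lemma}

\begin{proof}
The paths in (1) have bounded crossing number with all fragments, so Lemma \ref{lem-fill} applies. If $q'$ is adjacent to $q$, then by (1) the fragments of $(N,\mathbf x_{q'})$ have uniform size in $g_N(q)$. If $N$ has bounded $q$-size, then so do the fragments of $(N,\mathbf x_q)$. This proves (2).

For a multicurve $N$, there are finitely many possibilities for $g_N(q)^{-1}(N)$. With (2), this gives the first claim of (3). For the second, both $a$ and $b$ have bounded size in $\mu(a,b,\mathbf x_q)$. In (4) the mapping class of $g_N(q)$ also lies in a finite set, so we may correct $g_N(q)$ by one of finitely many homeomorphisms.
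\end{proof}

\section{Projections and Hulls}\label{s-domains}

Here we adapt the subsurface projections of Masur--Minsky \cite{MM2} to markings; see \cite{LT} for another fine version. The main result is Proposition \ref{prop-hull}, which plays the role of the hull estimates in \cite{BKMM}.

\subsection{Domains}
A \textit{domain} is a co-oriented PL curve $c$. Let $\cA_c$ be the set of oriented arcs that are properly embedded in the surface cut along $c$, start on the positive side of $c$, and lift to join distinct lifts of $c$. Join two such arcs by an edge if their crossing number is at most $I_0$.

The \textit{projection} of a curve is the set of its subarcs in $\cA_c$. The curve \textit{cuts} $c$ if this set is nonempty, which holds if it has positive geometric intersection number with $c$. The projection of a marking $m$ is the set of arcs in $\cA_c$ of $m$-size at most $L_0$. We write $d_c(\cdot,\cdot)$ for the diameter of the union of two projections.

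The uniform constant $L_0$ is chosen larger than $|c_m|_m$ and the bound in Lemma \ref{lem-gate}(1), and so large that the projection of a marking always contains an arc with distinct endpoints. Then $I_0$ is chosen so that arcs with disjoint interiors are adjacent, as are subarcs of one curve, and so that $d_c(m,m')\leq1$ when $d(m,m')\leq 1$. Thus $d_c(m,m')\leq d(m,m')+1$.

\begin{lemma}\label{lem-proj}
Let $c$ and $c'$ be domains.
\begin{enumerate}
\item An arc of $\cA_c$ of bounded $m$-size is at bounded $d_c$-distance from $m$.
\item A curve or embedded arc that contains no arc of $\cA_c$ is disjoint from some curve that is isotopic to $c$ and disjoint from $c$.
\item If $d_c(m,m')>\dd(m,m')+2$, then $\dd(c,m)\leq\dd(m,m')+2$.
\item Suppose $i(c,c')>0$ and $d_c(q,c')>3$ for a marking $q$. Then $d_{c'}(q,c)\leq2$. Moreover, each embedded arc in the projection of $q$ to $c$ properly contains one in the projection of $q$ to $c'$.
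\end{enumerate}
\end{lemma}

Part (4) is Behrstock's inequality \cite{Beh}, and the proof follows Leininger's.

\begin{proof}
For (1), such an arc $b$ is in the projection of $g_b(m)$. For (2), cut along $c$. The pieces that meet the positive copy of $c$ are inessential arcs and end segments. A regular neighborhood of these pieces and that copy of $c$, with disks filled in, is an annulus. Take its other boundary component.

For (3), some vertex on a geodesic from $c_m$ to $c_{m'}$ does not cut $c$, and (2) applies.

For (4), let $b$ be an embedded arc in the projection of $q$ to $c$. Suppose $b$ contains no arc of $\cA_{c'}$. Then (2) gives a curve that cuts $c$ and misses $b$ and $c'$, so $d_c(q,c')\leq3$, a contradiction. So $b$ contains such an arc. This arc is adjacent to the projection of $c$, since its interior misses $c$. It is a proper subarc, since otherwise $b$ would be adjacent to the projection of $c'$.
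\end{proof}

\begin{lemma}[No spirals]\label{lem-spiral}
Suppose $|c|_m\leq L$, and let $b\in\cA_c$ have $d_c(m,b)\leq L$. An initial segment of a lift of $b$ that stays within $m$-distance $L$ of its initial lift of $c$ has $m$-size bounded in terms of $L$.
\end{lemma}

\begin{proof}
After a bounded change of $m$ and a change of coordinates, $m$ is the identity and $c$ is a geodesic of uniform length. Let $\ell$ be a lift of $c$, and take a strip of bounded width on its positive side that is wide enough to contain the segment.

For $a\in\cA_c$, let $r(a)$ be the path that follows a lift of $a$ starting on $\ell$, continues along the lift of $c$ on which it ends, and stops on leaving the strip. This path is bounded if $a$ is in the projection of $m$. If $a'$ is adjacent to $a$, then $r(a')$ meets at most $I_0+1$ translates of $r(a)$ by the stabilizer of $\ell$. Each translate crosses the strip, so the diameter of $r(a')$ is bounded in terms of that of $r(a)$. Now induct along a path from $m$ to $b$.
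\end{proof}

\subsection{Hulls}
The next result says that a set of markings that is far from $m$, compared to its diameter, has a common large projection. It is essential later that $C_0$ does not depend on $\theta$.

\begin{proposition}\label{prop-hull}
There is a uniform $C_0$, and for each $\theta$ a constant $\Lambda$, so that the following holds. Let $m\in G$ and let $P\subset G$ be finite, with
\[
\dd(m,P)\leq\theta\qquad\text{and}\qquad d(m,P)>C_0\operatorname{diam}P+\Lambda.
\]
Then some domain $c$ with $|c|_m\leq\Lambda$ has $d_c(m,p)>\theta$ for all $p\in P$.
\end{proposition}

\begin{proof}
In this proof, bounds may depend on $\theta$, and \textit{small} means of bounded $m$-size. We use only small domains. Assume that for each of them some $p\in P$ has $d_c(m,p)\leq\theta$. We will bound $d(m,P)$.

A \textit{piece} is an embedded arc of $p$-size at most $L_0$ for some $p\in P$. A path is \textit{tame} if it is a concatenation of boundedly many pieces. Let $X$ be a connected union of boundedly many small embedded arcs, with $1\neq H_X\neq\pi$. A \textit{link} for $X$ is a path in $\bbH^2$ joining distinct components of $\tilde X$, so adding it to $X$ enlarges $H_X$. A link for $X=\emptyset$ is a lift of a homotopically nontrivial loop. All our links will be concatenations of boundedly many embedded arcs.

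For $X\neq\emptyset$, Lemma \ref{lem-fragments} gives a subgraph with boundedly many edges that carries $H_X$. Let $W$ be a thin regular neighborhood of it with complementary disks filled in. Let $c(X)$ be a component of $\partial W$, co-oriented out of $W$. This domain is small, as it runs at most twice along each edge. Each point of $\partial W$ is joined to $X$ within $W$ by a \textit{spur}, an arc of size at most $1$ in $m$ and in all $p\in P$. An arc in $\cA_{c(X)}$ gives a link: stop it at its first return to $W$ and add two spurs.

\smallskip
\textit{Step 1: each such $X$ has a small tame link.} We use downward induction on the subsurface carried by $X$, treating $X=\emptyset$ last. There is a sequence of links $a_0,\dots,a_n$ with $n$ bounded, $a_0$ small, $a_n$ tame, and each $\iota(a_j,a_{j+1})$ bounded. It comes from a path in $\cA_{c(X)}$, or in $\fcg$ when $X=\emptyset$. It suffices to shorten this sequence by one.

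By induction, there are boundedly many small pieces $N_1,\dots,N_s$ so that $X\cup a_0\cup N$ fills, where $N=\bigcup N_i$. For $j\geq1$, a \textit{gap} of $a_j$ is a subpath of a translate of $a_j$ whose interior misses $\tilde X\cup\tilde N$. Form a graph whose vertices are the lifts of the $N_i$ and the components of $\tilde X$. Join two vertices if they meet or are connected by a gap of $a_j$.

Following $a_j$ gives an edge path between distinct components of $\tilde X$. Take a shortest such path $v_0,\dots,v_k$. For $i\leq k/2$, the vertex $v_i$ is at distance exactly $i$ from the set of components of $\tilde X$. These vertices therefore lie in distinct $\pi$-orbits, and $k\leq2s+1$. We obtain a link $a_j'$ made of boundedly many gaps of $a_j$ and subarcs of the $N_i$. When $X=\emptyset$, use instead a shortest edge path between distinct lifts of a single $N_i$, or keep $a_j$ if it misses $\tilde N$.

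Gaps meet $\tilde N$ only at their endpoints, so $\iota(a_j',a_{j+1}')$ is bounded. The link $a_n'$ is tame. Each gap of $a_1$ has bounded crossing number with the arcs of $X\cup a_0\cup N$, so $a_1'$ is small by Lemma \ref{lem-fill}. Thus $a_1',\dots,a_n'$ is a shorter sequence.

\smallskip
\textit{Step 2: a uniform number of small pieces fill.} By Step 1, some union $Y$ of boundedly many small pieces fills. Every path of large enough bounded size meets $Y$. So there is a bounded $L$ with the following two properties. A path of size $L$ in $\bbH^2$ meets two lifts of one piece of $Y$. A path that runs from distance at most $1$ to distance $L$ from a given set meets two lifts of one piece of $Y$ that lie at different distances from that set.

Take $p\in P$. Either $c_p$ is small, or a small subarc of it meets two lifts of one piece of $Y$. In both cases two small pieces form a connected set $X$ with $H_X\neq1$.

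Now let $X$ be a connected union of small pieces with $1\neq H_X\neq\pi$, and let $c=c(X)$. Choose $p$ with $d_c(m,p)\leq\theta$, and an embedded arc $b$ in its projection. Start a lift of $b$ on a lift $\tilde c$, next to a component $\tilde X_0$ of $\tilde X$. Let $b'$ be its longest initial segment within $L$ of $\tilde c$. By Lemma \ref{lem-spiral}, $b'$ is small.

If $b'=b$, then $b$ and two spurs give a link. Otherwise $b'$ meets two lifts of one piece of $Y$ at different distances from $\tilde X_0$. These lifts differ by an element outside $H_X$, and we add this piece, $b'$ and a spur to $X$. Either way, three small pieces enlarge $H_X$. This happens only a uniform number of times.

\smallskip
\textit{Step 3.} Let $N_1,\dots,N_n$ be the pieces from Step 2, with $n$ uniform. Take $q_n\in P$ and put $q_{j-1}=g_{N_j}(q_j)$. Each $g_{N_j}$ is uniformly coarsely Lipschitz and moves some point of $P$ a uniform distance. Hence $d(q_0,P)\leq C_0(\operatorname{diam}P+1)$ for a uniform $C_0$. By Lemma \ref{lem-gate}(1) and induction, all fragments of $(N_1,\dots,N_n)$ have uniform size in $q_0$. They are also small, so $d(m,q_0)$ is bounded.
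\end{proof}

\begin{corollary}\label{cor-unique}
If $\dd(m,p)$ and $\sup_cd_c(m,p)$ are bounded, then so is $d(m,p)$.
\end{corollary}

\begin{corollary}\label{cor-close}
Let $\Xi$ be a coarsely Lipschitz map from $G$ or $G_0$ to $G$. If $\dd(\Xi m,m)$ is bounded over all $m$, then so is $d(\Xi m,m)$.
\end{corollary}

\begin{proof}
Lemma \ref{lem-proj}(3) bounds $d_c(m,\Xi m)$ unless $c$ is boundedly close to $m$. Use Lemma \ref{lem-push} to fix $k\in G_0$ so that $m'=mk$ is much farther from $m$ in $\fcg$. For the remaining $c$, Lemma \ref{lem-proj}(3) bounds $d_c(m',\Xi m')$. Also $d(m,m')$ and $d(\Xi m,\Xi m')$ are bounded. Apply Corollary \ref{cor-unique}.
\end{proof}

\section{Recovering the Graph from the Group}\label{s-extend}

In this section we prove Theorem \ref{thm-extend}. We show that paths in $G_0$ that avoid a ball of radius $s$ see the part of $\fcg$ spanned by curves of size $s$. We then let $s$ tend to infinity.

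\subsection{Bicorns}
Following Przytycki--Sisto \cite{PS}, a \textit{bicorn} of curves $a,b$ is $a$, or $b$, or a curve made of one arc of each. We use the following surgery. Suppose a lift of a subarc of $b$ meets two lifts of an arc $\alpha\subset a$. Then a minimal such subarc has interior disjoint from $\alpha$, and it closes up along $\alpha$ to a bicorn. If $b$ meets $\alpha$, then such a subarc exists, possibly going all the way around $b$.

\begin{lemma}\label{lem-bicorn}
The bicorns of $a$ and $b$ are at uniform Hausdorff distance from any geodesic $[a,b]$ in $\fcg$.
\end{lemma}

\begin{proof}
By Bowditch's criterion \cite[Proposition 3.1]{Bow}, it suffices to check that these sets are uniformly coarsely connected, form uniformly thin triangles, and have uniform diameter when $a,b$ are adjacent. The last point is clear. We use Lemma \ref{lem-gate}(3) throughout.

Suppose $a\neq b$ intersect. Grow an arc $\alpha\subset a$ from a point of $a\cap b$ until it contains $a\cap b$, adding one component of $a\cap b$ at a time. Surger $b$ along each of these arcs. Consecutive bicorns have uniform crossing number. The first is $b$, and the last has uniform crossing number with $a$.

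Next let $e=\alpha\cup\beta$ be a bicorn of $a,b$, and let $z$ be a third curve. If $z$ has crossing number at most $1$ with $\alpha$ and $\beta$, then it is close to $e$. Otherwise take a minimal subarc of $z$ whose lift meets two lifts of $\alpha$ or two lifts of $\beta$. It closes up to a bicorn of $a,z$ or of $b,z$ that has uniform crossing number with $e$.
\end{proof}

Fix $m\in G_0$. For $s\geq L_0$, let $\cK_s$ be the set of PL curves of $m$-size at most $s$, and let $\cB_s$ be the union of the geodesics between them. The set $\cB_s$ is uniformly quasiconvex. By Lemma \ref{lem-bicorn}, it lies uniformly close to $\cK_{4s}$. Let $\kappa_s$ be the nearest-point projection to $\cB_s$, and put
\[
\dd_s(a,b)=\dd(\kappa_sa,\kappa_sb).
\]
As before, a marking $p$ stands for $c_p$. For $s'\leq s$, the maps $\kappa_{s'}\kappa_s$ and $\kappa_{s'}$ are uniformly close.

\begin{lemma}\label{lem-key}
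There is a uniform $C$ so that if $\dd_s(a,b)>C$, then at most $C$ subarcs of $a$ and $b$, each of $m$-size at most $Cs$, have filling union.
\end{lemma}

\begin{proof}
We first describe a way to replace one side of a bicorn. Let $e=\zeta_0\cup N$ be a curve made of two arcs, with $\zeta_0$ in a curve $z$. Let $z'$ be a curve such that $[z,z']$ is far from $e$. Call a subarc \textit{free} if its interior misses $N$.

Free subarcs $\zeta\subset z$ and $\zeta'\subset z'$ have $\iota(\zeta,\zeta')\leq1$. Otherwise surgery gives a bicorn of $z,z'$ that has uniform crossing number with $e$, contrary to Lemma \ref{lem-bicorn}. This argument applies first to $\zeta=\zeta_0$, and then, using that case, to any $\zeta$. As $z$ is far from $e$, the union $N\cup z$ fills. Applying Lemmas \ref{lem-fragments} and \ref{lem-fill} to the fragments of $(N,z)$, we get
\begin{equation}\label{eq-free}
|\zeta'|_m\leq C\max(|N|_m,|z|_m)\qquad\text{for all free }\zeta'\subset z'.
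\end{equation}
Also $z'$ meets $N$, since otherwise it would have uniform crossing number with $e$. So a free subarc of $z'$ closes up along $N$ to a curve $e'$, and $e'$ is uniformly close to $e$.

Now suppose $\dd_s(a,b)$ is large. Then $[a,b]$ passes uniformly close to curves $c,c'\in\cK_{4s}$ that are far apart, in this order. Choose a bicorn $e=\alpha\cup\beta$ of $c,c'$ that is far from $[a,c]$ and from $[c',b]$, with $\alpha\subset c$ and $\beta\subset c'$.

Apply the replacement with $(N,z,z')=(\beta,c,a)$. We get a curve $\alpha'\cup\beta'$ close to $e$, where $\alpha'\subset a$ has $m$-size at most $Cs$ and $\beta'\subset c'$. Apply it again with $(N,z,z')=(\alpha',c',b)$. Then $\alpha'\cup b$ contains a curve far from $b$, so it fills. By \eqref{eq-free}, all fragments of $(\alpha',b)$ have $m$-size at most $Cs$. Conclude with Lemma \ref{lem-fragments}.
\end{proof}

\subsection{Divergence}
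We will use the following \textit{shrinking} construction. Let $\alpha$ be an embedded arc and let $Q\subset G_0$ be finite. There is an $h\in G_0$, supported in a thin disk around $\alpha$, so that
\[
|\alpha|_{hq}\leq1\qquad\text{and}\qquad D(q,hq)\leq|\alpha|_q+1\qquad\text{for all }q\in Q.
\]
One simply lets $h^{-1}$ take $\alpha$ to a tiny subarc of itself. Left multiplication by $h$ is an isometry, so it takes chains to chains.

\begin{proposition}\label{prop-div}
There is a uniform $C_1$ so that for all $m,p,p'\in G_0$ and $s\geq C_1$:
\begin{enumerate}
\item If $p,p'$ are joined by a chain of length $n$ outside the $C_1s$-ball about $m$, then $\dd_s(p,p')\leq C_1(n/s+1)$.
\item If $D(m,p)$ and $D(m,p')$ lie in $[C_1s,R]$, then $p,p'$ are joined outside the $s/C_1$-ball about $m$ by a chain of length at most $C_1(R+s\,\dd_s(p,p'))$.
\item For each curve $c$ there is a $p\in G_0$ with $C_1s\leq D(m,p)\leq4C_1s$ and $\dd_s(c,p)\leq C_1$.
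\end{enumerate}
\end{proposition}

\begin{proof}
For (1), cut the chain into steps $q,q'$ with $D(q,q')\leq s$. By \eqref{eq-size}, $c_q$ and $c_{q'}$ have $q$-size at most $3s$. If $\dd_s(q,q')$ were large, then Lemma \ref{lem-key} would give a filling set of arcs of size at most $Cs$ in both $m$ and $q$. Lemma \ref{lem-fill}(2) would then give $D(m,q)\leq Cs$, which is false for $C_1$ large.

For (3), let $\alpha$ be an arc of $m$-size $3C_1s$ that spirals in an annulus disjoint from $c$. Shrink $\alpha$ to obtain $p=hm$. The bounds on $D(m,p)$ follow from the construction and \eqref{eq-size}. The arc $\alpha$ has uniform crossing number with $c$ and with $c_p$. If $\dd_s(c,p)$ were large, Lemmas \ref{lem-key} and \ref{lem-fill}(1) would give $|\alpha|_m\leq Cs$.

For (2), take a uniform number of curves of uniform $p$-size whose union fills. By Lemma \ref{lem-fill}(2), one of them, say $a$, has $|a|_m>s$. It is uniformly close to $c_p$. The geodesic $[c_m,a]$ passes close to $\kappa_sa$ and then moves away from $\cB_s$. So there is a bicorn $e$ of $c_m$ and $a$, possibly $a$ itself, that is uniformly close to $\kappa_sa$ and is not in $\cK_s$. Since $c_m$ has uniform $m$-size, $e$ contains a subarc $\alpha$ of $a$ with $|\alpha|_m=s/4$. Define $e'$ and $\alpha'$ from $p'$ in the same way.

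Join $e$ to $e'$ by a path $e_0,\dots,e_n$ in $\fcg$ with $1\leq n\leq\dd_s(p,p')+C$. Put $\alpha_0=\alpha$ and $\alpha_n=\alpha'$. For the other $j$, let $\alpha_j$ be an arc of $m$-size $s/4$ that spirals in a thin annulus around $e_j$. Consecutive arcs are disjoint. For $1\leq j\leq n$, shrink $\alpha_{j-1}$ and $\alpha_j$ simultaneously to obtain $q_j\in G_0$ with $D(m,q_j)\leq s$. Put $q_0=p$ and $q_{n+1}=p'$. Then $\alpha_j$ has uniform size in both $q_j$ and $q_{j+1}$.

Join $q_j$ to $q_{j+1}$ by a chain of length at most $C(D(q_j,q_{j+1})+1)$, and shrink $\alpha_j$ for all of its terms. This moves the endpoints a uniform distance. So we get a chain of comparable length from $q_j$ to $q_{j+1}$ along which $\alpha_j$ has uniform size. By \eqref{eq-size}, it stays at distance at least $s/10$ from $m$. Concatenate these chains.
\end{proof}

\subsection{The extension}

\begin{proof}[Proof of Theorem \ref{thm-extend}]
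Bounds here depend on $K$. Fix $m\in G_0$, and let $\cB'_s$ and $\kappa'_s$ be defined from $\Phi(m)$. Fix a constant $A$ that is large compared to $K$ and $C_1$. Let $p_s(c)$ be given by Proposition \ref{prop-div}(3) at scale $A^2s$, and put
\[
f_s(c)=\kappa'_{As}(\Phi p_s(c)).
\]

\textit{The maps $f_s$ are quasi-isometric embeddings of $\cB_s$, with bounds independent of $s$.} Let $c,c'$ be adjacent. Part (2) of the proposition, at scale $A^2s$, joins $p_s(c)$ to $p_s(c')$ and to $p_{2s}(c)$ by chains of length at most $CA^2s$ outside the $A^2s/C_1$-ball about $m$. After applying $\Phi$ and filling in, we have chains outside the $C_1As$-ball about $\Phi(m)$. So part (1) shows that $f_s$ is coarsely Lipschitz, and that
\begin{equation}\label{eq-nested}
\dd\bigl(f_s(c),\kappa'_{As}f_{2s}(c)\bigr)\text{ is bounded.}
\end{equation}
Conversely, join $\Phi p_s(c)$ to $\Phi p_s(c')$ using part (2) at scale $As$. Apply a quasi-inverse of $\Phi$, and then part (1) at scale $s$. This bounds $\dd_s(c,c')$ linearly in terms of $\dd(f_sc,f_sc')$.

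\textit{The maps $f_s$ and $f_{2s}$ are boundedly close on $\cB_s$}, once $s$ exceeds a bounded $s_0$. Given $c\in\cB_s$, choose $c'\in\cB_s$ at a bounded distance from $c$ that is large enough for $f_sc$ and $f_sc'$ to be far apart. By \eqref{eq-nested}, $f_{2s}c$ and $f_{2s}c'$ have distant projections to $\cB'_{As}$. So the geodesic between them, which has bounded length, passes near $\cB'_{As}$. Hence $f_{2s}c$ is boundedly close to its projection, and so to $f_sc$.

\textit{The maps stabilize.} Put $\lambda(c)=\log_2\max(|c|_m,s_0)$ and
\[
\Delta(c,n,n')=\dd(f_{2^n}c,f_{2^{n'}}c).
\]
We have shown that $\Delta(c,n,n')\leq B(n'-n)$ for $n'\geq n\geq\lambda(c)$, with $B$ bounded.

For every $r\geq1$, each curve $c$ is uniformly close to the center of a triangle whose vertices $c^1,c^2,c^3$ satisfy $\dd(c,c^i)\geq r$ and $\lambda(c^i)\leq\lambda(c)+Cr$. Indeed, by Lemma \ref{lem-fill}(1), a path of size at most $1$ in $g_c(m)$ has $m$-size at most $C|c|_m$. So we may take $c^i$ to approximate $g_c(m)\psi_i^jc_0$, where $\psi_1,\psi_2,\psi_3$ are fixed independent pseudo-Anosov maps and $j$ is a uniform multiple of $r$.

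If two tripods in a hyperbolic space have distant centers, then for some $i$ the $i$th leg of each points away from the other center. Enlarging $B$, we find a $\delta>0$ so that for all large $M$:
\begin{itemize}
\item[$(*)$] If $n'\geq n\geq\lambda(c)+M$ and $\Delta(c,n,n')>B$, then some $c'$ has $\lambda(c')\leq\lambda(c)+M$ and $\Delta(c',n,n')\geq\delta M$.
\end{itemize}
Suppose $n\geq\lambda(c)+M$. By $(*)$ and the linear bound, $\Delta(c,n,n')\leq B$ whenever $n'-n<\delta M/B$. Summing, $\Delta(c,n,n')\leq B'$ whenever $n'-n\leq M$, where $B'$ does not depend on $M$. Fix an integer $M$ with $\delta M>B+B'$.

We claim that $\Delta(c,n,n')\leq B$ for all $n'\geq n\geq\lambda(c)+2M$. Take a counterexample with $n'-n$ minimal, and let $c'$ be given by $(*)$. Then $n\geq\lambda(c')+M$ and $\Delta(c',n,n')>B+B'$. So $n'>n+M$ and $\Delta(c',n+M,n')>B$. This is a smaller counterexample.

Define $\Phi^\dagger(c)=f_{2^n}(c)$ for large $n$. This is a quasi-isometric embedding of $\fcg$. As $\lambda(c_m)$ is bounded, $\Phi^\dagger(c_m)$ is boundedly close to $\cB'_s$ for a bounded $s$, and hence to $c_{\Phi(m)}$.

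\textit{The map $\Phi^\dagger$ is coarsely independent of $m$.} Take another base point, and let $s$ be large compared to its distance from $m$. By \eqref{eq-size}, its set $\cK_s$ lies between the sets $\cK_{s/2}$ and $\cK_{2s}$ for $m$, and likewise in the target. So the argument for \eqref{eq-nested} shows that the two versions of $f_s(c)$ have boundedly close projections to $\cB'_{As/2}$. As $s=2^n\to\infty$, both stay in a set of finite diameter, which is eventually uniformly close to $\cB'_{As/2}$. So they are boundedly close. It follows that $\Phi^\dagger(c_m)$ is boundedly close to $c_{\Phi(m)}$ for every $m\in G_0$.

Finally, let $\Psi$ be a quasi-inverse of $\Phi$. Then $\Psi^\dagger\Phi^\dagger$ and $\Phi^\dagger\Psi^\dagger$ are quasi-isometric embeddings that move $G_0c_0$ a bounded distance. Each curve $c$ is uniformly close to the center of a triangle with vertices in this orbit, namely $p_s(c^i)c_0$ for large $s$. So both compositions are boundedly close to the identity, and $\Phi^\dagger$ is a quasi-isometry.
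\end{proof}

\section{Recovering Isotopy Classes}\label{s-classes}

We now lift a quasi-isometry of $\fcg$ to $G$, following the strategy of Rafi--Schleimer \cite{RS}. We then show that the lift descends to $\Gamma$.

\subsection{Lifting to markings}
Call a map $G\to G$ \textit{$K$-admissible} if it is a $K$-quasi-isometry both for $d$ and for the pseudo-metric $\dd$.

\begin{proposition}\label{prop-lift}
For each $K$-quasi-isometry $F$ of $\fcg$ there is an admissible map $\hat F$, with bounded constant, so that $\dd(\hat Fm,Fc_m)$ is bounded.
\end{proposition}

\begin{proof}
We may assume $F$ takes PL values. Geodesic representatives embed $\mathcal C(S)$ isometrically in $\fcg$. Fix a large $r$, and simple closed geodesics $a_0,b_0$ at distance at least $r$ from $c_0$ so that $[a_0,b_0]$ passes uniformly close to $c_0$. Put $a_m=F(ma_0)$ and $b_m=F(mb_0)$. By Lemma \ref{lem-bicorn}, there is a bicorn $e_m$ of $a_m,b_m$ near $Fc_m$. Enter it as its two arcs, and define
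\[
\hat Fm=\mu(e_m,a_m,b_m).
\]
Then $\dd(\hat Fm,Fc_m)$ has a bound that does not depend on $r$.

Let $d(m,m')=1$. The four curves $ma_0,mb_0,m'a_0,m'b_0$ are joined by paths, of length bounded in terms of $r$, that stay at distance at least $r-C$ from $c_m$. To see this, take $m=1$. By Theorem \ref{thm-militon}, each curve has a bounded path to its geodesic representative that stays within $1$ of its isotopy class. There are finitely many possibilities for these geodesics, and complements of balls in $\mathcal C(S)$ are connected \cite[Theorem 1.1]{Wri}.

Applying $F$, we join $a_m,b_m,a_{m'},b_{m'}$ by bounded paths outside a ball about $Fc_m$ whose radius $r'$ grows with $r$. Let $c$ be a domain within $r'-3$ of $Fc_m$. Each vertex $z$ of these paths fills with $c$. For consecutive vertices $z,z'$, the markings $\mu(c,z)$ and $\mu(c,z')$ are uniformly close, because their fragments have uniform crossing numbers. So there is one marking $\nu$ in which $c$ has bounded size, as do all subarcs of the four curves whose interiors miss $c$.

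In particular, the fragments of $(c,e_m,a_m,b_m)$ have bounded size in $\nu$. An arc in the projection of $\hat Fm$ to $c$ has uniform crossing number with these fragments, so it too has bounded size in $\nu$. The same holds for $m'$. By Lemma \ref{lem-proj}(1), $d_c(\hat Fm,\hat Fm')$ is bounded. If $r$ is large, Lemma \ref{lem-proj}(3) gives a bound for all other $c$. So $\hat F$ is coarsely Lipschitz by Corollary \ref{cor-unique}. By Corollary \ref{cor-close}, the lift of a quasi-inverse of $F$ is a quasi-inverse of $\hat F$.
\end{proof}

\subsection{A deformation invariant}
We will attach to an admissible map a homology class in $\mathcal C(S)$ that does not change under deformation. The next lemma lets such classes locate a point of $\Gamma$.

\begin{lemma}\label{lem-steinberg}
There is a finite subcomplex $Z\subset\mathcal C(S)$ so that only finitely many elements of $\Gamma$ fix the image of $H_{2g-2}(Z)$ in $H_{2g-2}(\mathcal C(S))$ pointwise.
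\end{lemma}

\begin{proof}
Let $\Gamma'<\Gamma$ be torsion-free, orientation-preserving and of finite index. Put $n=4g-5$. By Harer \cite{Har}, $\Gamma'$ is a duality group of dimension $n$, and $H^n(\Gamma';\bbZ\Gamma')\cong H_{2g-2}(\mathcal C(S))$ equivariantly. Let $B<\Gamma'$ be the stabilizer of a nonseparating curve. It is virtually a $\bbZ$-extension of a finite-index subgroup of the mapping class group of a twice-punctured surface of genus $g-1$. By \cite{Har} again, $B$ is a duality group of dimension $n$. Consider the equivariant restriction map
\[
H^n(\Gamma';\bbZ\Gamma')\longrightarrow H^n(B;\bbZ\Gamma')=\bigoplus_{B\gamma}H^n(B;\bbZ[B\gamma]).
\]
It is nonzero. Otherwise restriction would vanish for all coefficients, since top-degree cohomology is right exact and commutes with direct sums. But Shapiro's isomorphism for a coinduced module factors through restriction.

The cosets $B\gamma$ correspond to curves. So some homology class has a nonempty finite set of curves as its support, and its stabilizer in $\Gamma'$ preserves this set. Take finitely many translates of the class whose supports together fill. Their common stabilizer is finite. Let $Z$ contain cycles representing them.
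\end{proof}

\begin{proposition}\label{prop-deform}
For each $K$ there are finite sets $P\subset G$ and $\Sigma\subset\Gamma$ with the following property. Let $\mathrm{id}=\Psi_0,\Psi_1,\dots,\Psi_n$ be $K$-admissible maps with $d(\Psi_jp,\Psi_{j+1}p)\leq K$ for all $j$ and all $p\in P$. Then the mapping class of $\Psi_n(1)$ lies in $\Sigma$.
\end{proposition}

\begin{proof}
\textit{Step 1: a cylinder of twists.} Let $k_t$, for $t\in[0,1]$, be an isotopy from the identity with $\dd(1,k_1)$ very large in terms of $K$ and $Z$. Choose two disjoint parallel representatives $\zeta^0,\zeta^1$ of each vertex $\zeta$ of $Z$, so that representatives of adjacent vertices are disjoint. For large $l$, triangulate $T=Z\times[0,1]$ with vertices $v=(\zeta,j/l)$. Let $c(v)$ be a PL approximation of $k_{j/l}(\zeta^{j\bmod2})$. Adjacent vertices then have disjoint curves (compare \cite{DHNS}).

Co-orient $c(v)$, and let $\tau_v$ be a positive PL twist in a thin annulus on its positive side. For $x\in T$ with barycentric coordinates $x_v$ and height $t$, and for a large $R$, put
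\[
p(x)=\Bigl(\prod_v\tau_v^{\lfloor Rx_v\rfloor}\Bigr)k_t.
\]
With constants independent of $R$, we have $d(p(x),p(x'))\leq CR|x-x'|+C$ on each simplex. We also have $d(1,p(x))\geq R/C-C$, since twist subgroups of $\Gamma$ are undistorted \cite{FLM}. The product of twists fixes $c(v)$ whenever $x_v>0$. So $\dd(1,p(x))$ is bounded independently of $R$. Moreover, $\dd(1,p(x))$ on $Z\times0$ and $\dd(k_1,p(x))$ on $Z\times1$ are bounded in terms of $Z$ alone.

For a $K$-admissible $\Psi$, a domain $c$ has \textit{weight} $w_c(x)=d_c(\Psi1,\Psi p(x))$ at $x$. We now make three choices, independent of $\Psi$, in the following order.
\begin{enumerate}
\item Choose $\theta_0$ large in terms of $K$, $T$ and $k_1$. By Lemma \ref{lem-proj}(3), a domain of weight above $\theta_0$ somewhere on $Z\times0$ is close to $\Psi1$. One of weight above $\theta_0$ somewhere on $Z\times1$ is close to $\Psi k_1$. So no domain does both.
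\item Choose a subdivision $T'$ of $T$ so fine that, for large $R$, the images under $\Psi p$ of the vertices of each simplex have diameter at most $1/2C_0$ times their distance from $\Psi1$.
\item Choose $\Theta$ much larger than $\theta_0$ plus $K$ times the number of vertices of $T'$. Then choose $R$ so that Proposition \ref{prop-hull} applies with $\theta=\Theta$.
\end{enumerate}
Thus each simplex of $T'$ has a domain, of $\Psi1$-size at most $\Lambda$, whose weight exceeds $\Theta$ at all its vertices. Let $P$ consist of $1$ and the $p(x)$ for vertices $x$ of $T'$.

\smallskip
\textit{Step 2: a map to the curve complex.} A \textit{system of thresholds} assigns a number $\theta_c\in[\theta_0,\infty]$ to each domain, finite for only finitely many, subject to two conditions. First, $|w_c(x)-\theta_c|>4$ for all vertices $x$ of $T'$. Second, for each simplex $\sigma$ of $T'$, the set
\[
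\cY(\sigma)=\{c: w_c(x)>\theta_c\text{ for all vertices }x\text{ of }\sigma\}
\]
is nonempty. Such systems exist. Use the domains from Step 1, and choose each threshold in $[\theta_0,\Theta]$ by the pigeonhole principle. We can even replace the margin $4$ by $2K+6$.

Write $c'<c$ if $i(c,c')>0$ and $d_{c'}(\Psi1,c)>3$. Lemma \ref{lem-proj}(4) has the following consequences.
\begin{itemize}
\item If $i(c,c')>0$ and both weights at $x$ exceed $\theta_0$, then up to exchanging the two domains, $d_{c'}(\Psi1,c)>\theta_0-3$ and $d_c(\Psi1,c')\leq2$. In particular $c'<c$.
\item If $c'<c$ and $w_c(x)>\theta_0$, then $d_c(\Psi p(x),c')>3$. Hence $w_{c'}(x)$ is within $2$ of $d_{c'}(\Psi1,c)$. Also each embedded arc in the projection of $\Psi p(x)$ to $c$ properly contains one in its projection to $c'$.
\end{itemize}
No arc of $\cA_c$ properly contains another, so the relation $<$ has no cycles in $\cY(\sigma)$. Thus $\cY(\sigma)$ has minimal elements. By the first point, their isotopy classes span a simplex of $\mathcal C(S)$.

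Let $\sigma\subset\sigma'$, so that $\cY(\sigma')\subset\cY(\sigma)$. Suppose $c\in\cY(\sigma')$, $c'\in\cY(\sigma)$ and $c'<c$. By the second point, $w_{c'}$ varies by at most $4$ on the vertices of $\sigma'$, so $c'\in\cY(\sigma')$. Hence minimal elements of $\cY(\sigma')$ are minimal in $\cY(\sigma)$.

Sending each $\sigma$ to the class of a minimal element of $\cY(\sigma)$ therefore defines a simplicial map $\rho$ from the barycentric subdivision of $T'$ to $\mathcal C(S)$. Different choices of minimal elements give contiguous maps.

\smallskip
\textit{Step 3: the homotopy class of $\rho$ is invariant.} The minimum of two systems of thresholds is again one. So to compare two systems we may assume $\theta'_c\leq\theta_c$ for all $c$. Use $\theta'_c$ for domains of weight above $\theta_0$ somewhere on $Z\times0$, and $\theta_c$ for the others. This is a third system. By choice (1), its map agrees with that of $\theta'$ on $Z\times0$ and with that of $\theta$ on $Z\times1$. Each end is a deformation retract of $T$, so all three maps are homotopic.

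Next, the weights for $\Psi_j$ and $\Psi_{j+1}$ differ by at most $2K+2$. A system for $\Psi_j$ with margin $2K+6$ is thus a system for $\Psi_{j+1}$, with the same sets $\cY(\sigma)$. The relation $<$ on these sets is also the same, by the first point in Step 2. So all the $\Psi_j$ give homotopic maps.

\smallskip
\textit{Step 4: the identity.} If $T'$ is fine enough, then each simplex $\sigma$ has a vertex $v(\sigma)$ of $T$ whose coordinate is at least $1/(2\dim T+2)$ on $\sigma$. Put $v=v(\sigma)$. For $x\in\sigma$, arcs in the projection of $p(x)$ to $c(v)$ spiral about $c(v)$ a number of times that grows with $R$. By Lemma \ref{lem-spiral}, $w_{c(v)}(x)>\Theta$ when $R$ is large.

So we may give finite thresholds to the domains $c(v)$ only. We may assume that $\theta_0-3$ exceeds all the numbers $d_{c(v')}(1,c(v))$ with $i(c(v),c(v'))>0$. Then all elements of $\cY(\sigma)$ are minimal, and we can take $\rho(\sigma)=[c(v(\sigma))]$. The map $\sigma\mapsto v(\sigma)$ is a simplicial approximation of the identity. So $\rho$ restricted to $Z\times0$ is homotopic to the inclusion of $Z$.

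Finally, let $\gamma$ be the class of $\Psi_n(1)$, and define $\rho$ for $\Psi_n$ using the domains from Step 1. Then $\gamma^{-1}\rho$ takes values in classes of length at most $\Lambda$, so it is one of finitely many simplicial maps. Its restriction to $Z\times0$ is homotopic to $\gamma^{-1}|_Z$. By Lemma \ref{lem-steinberg}, this leaves finitely many possibilities for $\gamma$.
\end{proof}

\begin{corollary}\label{cor-base}
Let $\hat F$ be admissible. After a bounded change of $\hat F$ and left multiplication by a homeomorphism, $\hat F(1)=1$ and $\hat Fm$ is isotopic to $m$ for all $m$.
\end{corollary}

\begin{proof}
Let $\hat F'$ be a quasi-inverse. Let $q\in G$ and $m=\hat Fq$, and let $h_t$ be an isotopy from the identity to $h\in G_0$. The maps
\[
x\longmapsto m^{-1}\hat F(h_t\hat F'(mx))
\]
are admissible with a bounded constant, and the first is boundedly close to the identity. On a finite set, nearby values of $t$ give boundedly close maps. So Proposition \ref{prop-deform} shows that the classes of $\hat F(hq)$ and $\hat F(q)$ are boundedly close in $\Gamma$.

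The same holds for $\hat F'$, so $\hat F$ descends to a quasi-isometry of $\Gamma$. By \cite[Theorem 1.1]{BKMM}, a quasi-isometry of $\Gamma$ is within a distance, bounded in terms of its constants, of a left multiplication. The corollary follows.
\end{proof}

\section{Building the Homeomorphism}\label{s-homeo}

Let $\hat F$ and a quasi-inverse $\hat F'$ be normalized as in Corollary \ref{cor-base}. We first show that they preserve disjointness of supports. This gives an automorphism of a poset of subsurfaces, which we show is induced by a homeomorphism. Until \S\ref{ss-finish}, bounds may also depend on the curves under discussion.

For $m,m'\in G_0$ and $y\in S$, let $D_y(m,m')$ be the distance between $\tilde m^{-1}\tilde y$ and $\tilde m'^{-1}\tilde y$, where $\tilde y$ is a lift of $y$.

\subsection{Supports}
For each simple closed geodesic $\alpha$, fix a collar $A_\alpha$. Fix also a homeomorphism $\psi$ that is the identity on $A_\alpha$ and whose class is pseudo-Anosov on each complementary component.

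\begin{definition}
Markings $m,m'\in G_0$ are {\rm $\alpha$-related} with constant $C$ if there are sequences $(m_n)$ and $(m'_n)$, indexed by $\bbZ$, with the following properties. We have $m_0=m$ and $m_0'=m'$. Both $m_n$ and $m_n'$ are isotopic to $\psi^n$. Consecutive terms of each sequence are within $C$, and $\sup_nd(m_n,m_n')<\infty$.
\end{definition}

Up to changing the constant, this relation is preserved by $\hat F$ and $\hat F'$, by left multiplication by $G_0$, and by bounded changes of $m$ and $m'$.

For a closed annulus $A$ in the class $\alpha$, let $G_0(A)$ be the group of elements of $G_0$ supported in $A$. \textit{If $\partial A$ has bounded $m$-size, then $m$ and $fm$ are $\alpha$-related with bounded constant for all $f\in G_0(A)$.} Indeed, by Lemma \ref{lem-gate}(4) we may assume $m(A_\alpha)=A$. Then $m_n=m\psi^n$ and $m_n'=fm\psi^n$ are at constant distance.

The next lemma is a flaring argument, of the kind used for surface group extensions in \cite{FM}.

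\begin{lemma}\label{lem-flare}
Let $m,m'$ be $\alpha$-related with bounded constant. For $y\in\bbH^2$, let $I$ be the geodesic segment from $\tilde m^{-1}y$ to $\tilde m'^{-1}y$.
\begin{enumerate}
\item The projection of $I$ to any lift of a simple closed geodesic $\beta\neq\alpha$ has bounded length.
\item For each $T$, if $I$ is long enough then its projection to some lift of $\alpha$ has length at least $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda$ be a stable or unstable measured geodesic lamination of a component of $\psi$. Lift $m_n$ and $m_n'$ at finite distance from $\tilde\psi^n$. Let $x_n$ be the $\lambda$-measure of the segment from $\tilde m_n^{-1}y$ to $\tilde m_n'^{-1}y$. The endpoints at time $n+1$ are boundedly close to the $\tilde\psi^{-1}$-images of those at time $n$.

So in one direction of time, each step takes $x_n$ to at least $\kappa x_n-C$, where $\kappa>1$ is the stretch factor. As $\sup x_n<\infty$, we get $x_0\leq C/(\kappa-1)$. Thus $I$ has bounded measure for all these laminations.

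The only complete geodesics that cross none of them are the lifts of $\alpha$. This gives (1), since a long projection to a line means that $I$ follows that line closely. It also gives (2) by compactness, since a very long $I$ contains long subsegments of tiny measure.
\end{proof}

For $\alpha\neq\beta$, a \textit{rectangle} consists of $m_{ij}\in G_0$, for $i,j\in\{0,1\}$, so that $m_{0j},m_{1j}$ are $\alpha$-related and $m_{i0},m_{i1}$ are $\beta$-related, with bounded constants. The maps $\hat F$ and $\hat F'$ preserve rectangles.

\begin{lemma}\label{lem-rectangle}
For a rectangle, $\min\{D_y(m_{00},m_{10}),D_y(m_{00},m_{01})\}$ is bounded over all $y$.
\end{lemma}

\begin{proof}
Put $u_{ij}=\tilde m_{ij}^{-1}\tilde y$, and suppose both distances are large. Then $u_{00},u_{10}$ have distant projections to a lift $\ell$ of $\alpha$, and $u_{00},u_{01}$ have distant projections to a lift $\ell'$ of $\beta$. By Lemma \ref{lem-flare}(1), the projection of $u_{ij}$ to $\ell$ coarsely depends only on $i$, and its projection to $\ell'$ only on $j$.

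So some $u_{ij}$ projects to $\ell$ far from the projection of $\ell'$, and to $\ell'$ far from the projection of $\ell$. This is impossible. By the first condition, the perpendicular from $u_{ij}$ to $\ell'$ passes within $1$ of $\ell$, which contradicts the second.
\end{proof}

For an essential annulus $A$, define
\[
\delta_A(y)=\sup_{f\in G_0(A)}D_y(1,\hat Ff),
\]
and define $\delta'_A$ in the same way from $\hat F'$. These functions are lower semicontinuous on $S$. They are unbounded, since $G_0(A)$ is unbounded.

\begin{lemma}\label{lem-supports}
Let $A$ and $B$ be annuli that are not isotopic.
\begin{enumerate}
\item If $A$ and $B$ are disjoint, then $\min(\delta_A,\delta_B)$ is bounded.
\item $\delta_A$ is bounded on $B$ if and only if $\delta'_B$ is bounded on $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f\in G_0(A)$ and $f'\in G_0(B)$. For (1), apply $\hat F$ to the rectangle $1,f,f',ff'$.

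For (2), suppose $\delta_A$ is bounded on $B$, and put $q=\hat Ff$. Then $\partial B$ has bounded $q$-size, so $1,q,f',f'q$ is a rectangle. Applying $\hat F'$ bounds $\min\{D_y(1,f),D_y(1,\hat F'f')\}$. For $y$ in the interior of $A$, we can choose $f$ to make the first term large. So $\delta'_B$ is bounded on the interior of $A$, and hence on $A$. The converse is symmetric.
\end{proof}

\subsection{An order on half-surfaces}
Fix a separating simple closed geodesic $\gamma$, with a left side and a right side. A curve $c$ isotopic to $\gamma$ has closed sides $L_c$ and $R_c$. Put $U_c=\operatorname{int}L_c$, and write $a\prec b$ if $L_a\subset U_b$.

Fix finite systems of simple closed geodesics, other than $\gamma$, that have connected union and fill the two sides of $\gamma$. Annuli in these classes are \textit{left} and \textit{right} annuli. Each $L_c$ is a finite union of left annuli, with every class represented, and similarly for $R_c$.

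We use primed letters for curves in the target of $\hat F$. Write $c'\preceq c$ if $\delta_B$ is bounded on $L_{c'}$ for all right annuli $B\subset R_c$. By Lemma \ref{lem-supports}(2), this holds exactly when $\delta'_A$ is bounded on $R_c$ for all left annuli $A\subset L_{c'}$. So it is enough to test finitely many $B$ that cover $R_c$. Define $c\preceq c'$ by exchanging left and right. The next two lemmas also hold with source and target exchanged.

\begin{lemma}\label{lem-transitive}
If $c'\preceq c\preceq c''$, then $L_{c'}\subset L_{c''}$.
\end{lemma}

\begin{proof}
Take a left annulus $A\subset L_{c'}$ and a right annulus $B\subset R_{c''}$. Let $f\in G_0(A)$ and $f'\in G_0(B)$. Then $D_y(1,\hat F'f)$ is bounded for $y\in R_c$. By Lemma \ref{lem-gate}(4), there is a $q\in G_0$ boundedly close to $\hat F'f$ with $q(c)=c$.

Extend $q^{-1}|_{R_c}$ to $k\in G_0$ by interpolating linearly to the identity across a collar of $c$. Then $\|k\|$ is bounded. So $f_1=qk$ is supported in $L_c$ and is boundedly close to $\hat F'f$. Likewise some $f_2$ supported in $R_c$ is boundedly close to $\hat F'f'$.

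As $f_1$ and $f_2$ commute, $1,f_1,f_2,f_1f_2$ is a rectangle. Applying $\hat F$ bounds $\min\{D_y(1,f),D_y(1,f')\}$ over all $f,f',y$. So $A$ and $B$ have disjoint interiors, and hence so do $L_{c'}$ and $R_{c''}$.
\end{proof}

\begin{lemma}\label{lem-between}
If $a\prec b$, then there are $c',c''$ with $a\preceq c'\prec c''\preceq b$.
\end{lemma}

\begin{proof}
Let $\delta_-$ be the maximum of $\delta_A$ over a finite family of left annuli with union $L_a$. Define $\delta_+$ from $R_b$ in the same way. Let $\delta_0=\delta_A$ for an annulus $A$ between $a$ and $b$. By Lemma \ref{lem-supports}(1), for large $T_0$ the open sets $O_\bullet=\{\delta_\bullet>T_0\}$ are pairwise disjoint.

\textit{Tracks.} Let $A$ be one of these annuli, of class $\alpha$. Let $T>T_0$, and let $y\in\bbH^2$ be a point where $\delta_A$ is very large compared to $T$. By Lemma \ref{lem-flare}(2), there are $f\in G_0(A)$ and a lift $\ell$ of $\alpha$ with the following property. Let $u$ be the lift of $(\hat Ff)^{-1}$. The projection $t$ to $\ell$, suitably parametrized, has $t(y)=0$ and $t(uy)\geq3T$.

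The set $\{z:t(uz)\geq3T\}$ is path connected, and $t$ is unbounded on it. Follow a path from $y$ in this set until $|t|=T$. We call this a \textit{track} of length $T$ along $\ell$. For $z$ on the track we have $t(uz)-t(z)\geq2T$. So $\delta_A(z)>T_0$, and the segment $[z,uz]$ passes within $1$ of $\ell$. Let $\ell'$ be a lift of any other geodesic among $\gamma$ and our two systems. By Lemma \ref{lem-flare}(1), the union of the track and $\ell$ has bounded projection to $\ell'$, independently of $T$.

Suppose $\ell$ and $\ell'$ cross, and take long tracks along both. Translate them so that their projections extend far to both sides of the crossing point. Each then joins two half-planes at the ends of its own line, and avoids two half-planes at the ends of the other line. So they intersect. This remains true after translating either track by one period of its line.

Choose a long track for each left class, and perturb these to be PL. It follows that their union $X_-\subset O_-$ is connected and carries the group of the left side of $\gamma$. Define $X_+\subset O_+$ in the same way. The complement of $X_-\cup X_+$ consists of disks and one annulus isotopic to $\gamma$. So a path in this complement with bounded projections to all lifts of $\gamma$ has bounded size.

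Hence there are $T_1,T_2$ so that each point with $\delta_->T_1$ is joined to $X_-$ by an initial segment of a track, lying in $O_-$ and of size at most $T_2$. Let $E_-$ be the closure of the union of $X_-$ and these segments. Define $E_+$ in the same way. Both sets are compact and connected.

\textit{The sets $E_-$ and $E_+$ are disjoint.} Suppose they share a point $w$. Then $w\notin O_0$. Let $Q\subset O_0$ be a very long track along a lift of $\gamma$. A small disk about $w$ misses $Q$. Passing through this disk, we join $X_-$ to $X_+$ by a path of size at most $2T_2+1$ that misses $Q$. This path crosses the annulus, so the complement of its union with $X_-\cup X_+$ lifts to regions of diameter bounded independently of $Q$. But $Q$ lies in this complement, a contradiction.

Take disjoint connected subsurface neighborhoods of $E_-$ and $E_+$, and fill in disks. They carry the two sides of $\gamma$, so they are $L_{c'}$ and $R_{c''}$ with $c'\prec c''$. Now $\delta_-\leq T_1$ on $R_{c'}$ and $\delta_+\leq T_1$ on $L_{c''}$, as required.
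\end{proof}

Let $\cU$ be the set of connected open $U\subset S$ whose fundamental group maps isomorphically to a conjugate of that of the left side of $\gamma$. These are exactly the unions of sequences $U_{c_1}\subset U_{c_2}\subset\cdots$ with $c_1\prec c_2\prec\cdots$. Define
\[
\Omega(U)=\bigcup\{U_{c'}: c'\preceq c\text{ for some }c\text{ with }L_c\subset U\}.
\]
Given an exhaustion $(c_n)$ of $U$, choose $c_n\preceq c_n'\prec c_n''\preceq c_{n+1}$. By Lemma \ref{lem-transitive}, $(c_n')$ is an exhaustion of $\Omega(U)$. So $\Omega(U)\in\cU$, and the map defined in the same way from $\hat F'$ is inverse to $\Omega$. Thus $\Omega$ is an automorphism of the poset $(\cU,\subset)$.

\subsection{From half-surfaces to points}

\begin{proposition}\label{prop-points}
For each automorphism $\Omega$ of $(\cU,\subset)$ there is an $h\in G$ so that $h(V-U)=\Omega V-\Omega U$ whenever $U\subset V$.
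\end{proposition}

\begin{proof}
Increasing unions are suprema in $\cU$, so $\Omega$ preserves them. It therefore also preserves the relation $\overline U\subset V$.

\smallskip
\textit{Step 1: if $U_1$, $U_2$ and $U_0=U_1\cap U_2$ are in $\cU$, then $\Omega$ preserves their intersection and union.} By van Kampen's theorem, $U_1\cup U_2\in\cU$. The component of $\Omega U_1\cap\Omega U_2$ that contains $\Omega U_0$ is in $\cU$, so it equals $\Omega U_0$.

Suppose there is another component. Take a shortest geodesic segment $[y,z]$ from a point $y$ of it to its frontier. We may assume $z\notin\Omega U_1$. Then $\Omega U_1-[y,z)$ is in $\cU$. Call it $\Omega V$, so that $U_0\subset V\subsetneq U_1$. Now $V\cup U_2\in\cU$, and its image contains $\Omega V\cup\Omega U_2\supset\Omega U_1$. So $U_1\subset V\cup U_2$, which forces $V=U_1$. This is a contradiction.

Hence $\Omega U_1\cap\Omega U_2=\Omega U_0$. Then $\Omega U_1\cup\Omega U_2$ is in $\cU$, so it equals $\Omega(U_1\cup U_2)$.

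\smallskip
\textit{Step 2: local analysis.} Fix $y\in S$. Put $\nu(c)=1$ if $y\in\Omega U_c$, and $\nu(c)=0$ otherwise. Let $c$ be smooth, with a collar $c\times(-1,1)$ whose negative half lies in $L_c$. Regard $\nu$ as a function of continuous $f:c\to(-1,1)$, through their graphs. By Step 1, it preserves maxima and minima.

We now use an argument of Kaplansky \cite{Kap}. There is an $x\in c$ so that $\nu(f')=1$ and $f(x)>f'(x)$ imply $\nu(f)=1$. If not, compactness gives functions with $\nu(f_i)=0$, $\nu(f_i')=1$ and $\max_if_i>\min_if_i'$ everywhere, which is impossible. As $\Omega$ preserves increasing unions, it follows that $\nu$ is either constant or given by a condition $f(x)>t$.

So on a $C^1$-neighborhood of $c$, either $\nu$ is constant, or there is a unique $x\in c$ with
\[
\nu(e)=1\iff x\in U_e.
\]
In the second case we call $x$ a \textit{witness} at $c$.

\smallskip
\textit{Step 3: all witnesses for $y$ coincide.} Along a smooth isotopy of curves through $x$, the set of times at which $x$ is a witness is open. By Step 2 it is also closed.

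Suppose $x\neq x'$ are witnesses at $c$ and $c'$. Write $c'=f(c)$ for a diffeomorphism $f\in G_0$ with $f(x)\neq x'$, and let $\tilde x'$ be a lift of $x'$. By pushing a point along a path that avoids $x$, find a diffeomorphism $f_1$ that is isotopic to the identity relative to $x$ and whose lift takes $\tilde f^{-1}\tilde x'$ to $\tilde x'$. Then the lift of $f_2=ff_1^{-1}$ fixes $\tilde x'$. So $f_2$ is isotopic to the identity relative to $x'$, by the Birman exact sequence. Both $x$ and $x'$ are then witnesses at $f_1(c)=f_2^{-1}(c')$, a contradiction.

\smallskip
\textit{Step 4.} If $a\prec b$ are smooth and $y\in\Omega U_b-\Omega U_a$, then there is a witness at some curve of a smooth foliation of the annulus between them. Since $\Omega$ is onto, every $y$ has a witness, which we call $\varphi(y)$. Exhausting $U$ and $V$ by smooth half-surfaces gives
\[
\varphi(\Omega V-\Omega U)\subset V-U\qquad\text{whenever }U\subset V.
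\]
In the same way, $\Omega^{-1}$ gives a map $h$ with $h(V-U)\subset\Omega V-\Omega U$. Each point is the intersection of the sets $V-U$ that contain it, so $h$ and $\varphi$ are inverse bijections. Thus $h(V-U)=\Omega V-\Omega U$.

The open annuli $U_b-L_a$, for $a\prec b$, form a subbasis for the topology of $S$. Let $a_n$ decrease strictly to $a$. Then
\[
h(U_b-L_a)=\bigcup_n(\Omega U_b-\Omega U_{a_n})=\bigcup_n\bigl(\Omega U_b-\overline{\Omega U_{a_n}}\bigr)
\]
is open. So $h$ is an open bijection of $S$, and hence a homeomorphism.
\end{proof}

\subsection{Conclusion}\label{ss-finish}

\begin{proposition}\label{prop-graph}
Every $K$-quasi-isometry $F$ of $\fcg$ is within a distance, bounded in terms of $K$ and $S$, of a homeomorphism.
\end{proposition}

\begin{proof}
After composing $F$ with a homeomorphism, we may assume its lift $\hat F$ is normalized. For each separating class $\gamma$, Proposition \ref{prop-points} gives a homeomorphism $h_\gamma$. Let $c$ be isotopic to $\gamma$, and choose $a\prec c\prec b\preceq c'$ with $c'$ a PL curve. Then $h_\gamma(c)\subset\Omega U_b\subset U_{c'}$, so $h_\gamma(c)$ is disjoint from $c'$.

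Let $A\subset U_c$ be a left annulus, and let $m$ be a marking in which $c$ has uniform size. The set $Q=\hat F(G_0(A)m)$ is unbounded in $G$. In $\fcg$, it lies within a distance of $Fc$ that depends only on $K$ and $S$. It is at finite Hausdorff distance from $\hat F(G_0(A))$, and $\delta_A$ is bounded on $c'$. So $\sup_{q\in Q}|c'|_q<\infty$.

By Corollary \ref{cor-unique}, there are $q,q'\in Q$ and domains $w$ with $d_w(q,q')$ arbitrarily large. By Lemma \ref{lem-proj}(1), $c'$ does not cut $w$ once this quantity is large enough, so $\dd(c',w)\leq2$. By Lemma \ref{lem-proj}(3), $\dd(w,q)$ is bounded in terms of $K$ and $S$. Hence so is $\dd(Fc,h_\gamma c)$.

Any two isotopy classes are at finite Hausdorff distance, since $G_0$ acts transitively on each. So by Lemma \ref{lem-push}, $h_\gamma$ does not depend on $\gamma$. Every curve is within distance $1$ of a separating curve, which completes the proof.
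\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By Theorem \ref{thm-extend} and Proposition \ref{prop-graph}, there is an $h\in G$ so that $\dd(h^{-1}\Phi(f),f)$ is bounded over $f\in G_0$. By Corollary \ref{cor-close}, $d(h^{-1}\Phi(f),f)$ is bounded. Put $k=h^{-1}\Phi(1)$. Then $d(1,k)$ is bounded and $hk\in G_0$. So $\Phi(f)$ and $hfk$ are elements of $G_0$ at bounded $d$-distance. By Lemma \ref{lem-bounded}, $D(\Phi(f),hfk)$ is bounded.

Conjugation by any $h\in G$ is a quasi-isometry of $G_0$, because $h$ lifts to a quasi-isometry of $\bbH^2$. It is at constant distance from $f\mapsto hfk$. If it is at finite distance from the identity, then $h$ moves the isotopy class of $c_0$ a bounded distance, so $h=1$ by Lemma \ref{lem-push}. This proves uniqueness and the final claim.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-groups}]
Left translations of $H$ give quasi-isometries $\Phi_x$ of $G_0$, for $x\in H$, with common constants. By Theorem \ref{thm-main}, they define a homomorphism $x\mapsto h_x$ to $G$. By the proof above, $d(h_x,\Phi_x(1))$ is bounded, so the image in $\Gamma$ is finite. On the kernel of $H\to\Gamma$, the map $x\mapsto h_x$ is boundedly close to the quasi-isometry $x\mapsto\Phi_x(1)$.
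\end{proof}

\begin{thebibliography}{99}
\bibitem{Beh} J. Behrstock, Asymptotic geometry of the mapping class group and Teichm\"uller space, \textit{Geom. Topol.} 10 (2006).
\bibitem{BKMM} J. Behrstock, B. Kleiner, Y. Minsky and L. Mosher, Geometry and rigidity of mapping class groups, \textit{Geom. Topol.} 16 (2012).
\bibitem{Boo} K. W. Booth, Automorphisms of smooth fine curve graphs, arXiv:2410.21463.
\bibitem{BNV} K. W. Booth, A. Nolte and Y. Verberne, Graphs of quasicircles and quasiconformal homeomorphisms, arXiv:2601.09892.
\bibitem{BHW} J. Bowden, S. Hensel and R. Webb, Quasi-morphisms on surface diffeomorphism groups, \textit{J. Amer. Math. Soc.} 35 (2022).
\bibitem{Bow} B. Bowditch, Uniform hyperbolicity of the curve graphs, \textit{Pacific J. Math.} 269 (2014).
\bibitem{DHNS} R. Dickmann, Z. Himes, A. Nolte and R. Shapiro, Homotopy types of fine curve and fine arc complexes, arXiv:2602.09897.
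\bibitem{DS} R. Dickmann and R. Shapiro, Large flats in large subgraphs of fine curve graphs, arXiv:2604.25086.
\bibitem{FLM} B. Farb, A. Lubotzky and Y. Minsky, Rank-1 phenomena for mapping class groups, \textit{Duke Math. J.} 106 (2001).
\bibitem{FM} B. Farb and L. Mosher, The geometry of surface-by-free groups, \textit{Geom. Funct. Anal.} 12 (2002).
\bibitem{Ham} U. Hamenst\"adt, Geometry of the mapping class groups III: Quasi-isometric rigidity, arXiv:math/0512429.
\bibitem{Har} J. Harer, The virtual cohomological dimension of the mapping class group of an orientable surface, \textit{Invent. Math.} 84 (1986).
\bibitem{Kap} I. Kaplansky, Lattices of continuous functions, \textit{Bull. Amer. Math. Soc.} 53 (1947).
\bibitem{Kra} I. Kra, On the Nielsen--Thurston--Bers type of some self-maps of Riemann surfaces, \textit{Acta Math.} 146 (1981).
\bibitem{LRW} F. Le Roux and M. Wolff, Automorphisms of some variants of fine graphs, arXiv:2210.05460.
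\bibitem{LMPVY} A. Long, D. Margalit, A. Pham, Y. Verberne and C. Yao, Automorphisms of the fine curve graph, arXiv:2108.04872.
\bibitem{LT} Y. Long and D. Tan, Connectedness of the Gromov boundary of fine curve graphs, arXiv:2401.15383.
\bibitem{MR} K. Mann and C. Rosendal, Large scale geometry of homeomorphism groups, \textit{Ergodic Theory Dynam. Systems} 38 (2018).
\bibitem{MM1} H. Masur and Y. Minsky, Geometry of the complex of curves I, \textit{Invent. Math.} 138 (1999).
\bibitem{MM2} H. Masur and Y. Minsky, Geometry of the complex of curves II, \textit{Geom. Funct. Anal.} 10 (2000).
\bibitem{Mil} E. Militon, Distortion elements for surface homeomorphisms, \textit{Geom. Topol.} 18 (2014).
\bibitem{PS} P. Przytycki and A. Sisto, A note on acylindrical hyperbolicity of mapping class groups, \textit{Adv. Stud. Pure Math.} 73 (2017).
\bibitem{RS} K. Rafi and S. Schleimer, Curve complexes are rigid, \textit{Duke Math. J.} 158 (2011).
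\bibitem{Whi} J. Whittaker, On isomorphic groups and homeomorphic spaces, \textit{Ann. of Math.} 78 (1963).
\bibitem{Wri} A. Wright, Spheres in the curve graph and linear connectivity of the Gromov boundary, arXiv:2304.03004.
\end{thebibliography}

\end{document}
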